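\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\pa}{\partial}
\newcommand{\m}{\mathtt m}
\newcommand{\cc}{\mathtt c}
\newcommand{\h}{\mathsf h}
\newcommand{\rr}{\mathsf r}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}

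\begin{document}
\title[Stability and instability for the Euler--Korteweg system]
{Almost global stability of the Euler--Korteweg system on flat tori,
and its failure in Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the quasi-linear Euler--Korteweg system, with arbitrary analytic
capillarity, on any flat torus of any dimension. For almost every value of one
parameter, data of size $\e$ in $H^s$, $s\gg1$, give solutions of size $O(\e)$
for times $\e^{-r}$, with $r$ arbitrary, provided that their Fourier coefficients
have Gevrey decay beyond an arbitrarily large power of $1/\e$. Such time scales
were known for the quantum hydrodynamic system, which is conjugate to a
semi-linear equation. We also prove that the decay condition cannot be dropped.
For generic capillarity, on every rectangular torus of dimension $d\ge2$, there
are smooth solutions whose $H^s$ norm grows from $\e$ to $c\e e^{c\e t}$. Hence in
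Sobolev spaces the stability time $\e^{-1}$ of the local theory is optimal. The
first result rests on a Nekhoroshev type confinement of high frequencies, the
second on repeated capture into resonance.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The irrotational Euler--Korteweg system near a constant density $\m>0$ is
\begin{equation}\tag{EK}\label{EK}
\left\{\begin{aligned}
\pa_t\rho&=-\dv((\m+\rho)\nabla\phi),\\
\pa_t\phi&=-\tfrac12|\nabla\phi|^2-g(\m+\rho)+K(\m+\rho)\Delta\rho
+\tfrac12K'(\m+\rho)|\nabla\rho|^2 .
\end{aligned}\right.
\end{equation}
We pose it on a flat torus $\R^d/\Gamma$ with dual lattice $\Lambda$. The functions
$g$ and $K>0$ are smooth, and
\[
\beta:=g'(\m)/K(\m)>0 .
\]
Since $\phi$ matters only up to a function of time, both components of
$u=(\rho,\phi)$ are taken with zero mean. We write
$u=\sum_{j\in\Lambda\setminus\{0\}}u_je^{\ii j\cdot x}$ and
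$\|u\|_s^2=\sum|j|^{2s}|u_j|^2$.

By the local theory, data of size $\e$ remain of size $O(\e)$ for times
$O(\e^{-1})$. For the quantum hydrodynamic system, that is for $K(\rho)=\kappa/\rho$,
Feola, Iandoli and Murgante \cite{FIM} reached the time $\e^{-1-1/(d-1)}$, up to a
logarithm, on almost every rectangular torus
$\T^d_\nu=\prod_i\R/2\pi\nu_i\Z$, $d=2,3$. For the same $K$, the time $\e^{-r}$ was then
obtained for every $r$ in \cite{BFM,BFLM}. These results rely on the
Madelung transform, which makes the equation semi-linear. The case of a general
capillarity is raised as an open problem in \cite{FIM}. We give the following two
answers.

\begin{theorem}[\bf Almost global stability]\label{thm1}
Let $d\ge1$ and let $\Gamma$ be any lattice. There is a set
$\mathcal B\subset(0,\infty)$ of full measure with the following property. Assume that
$K,g$ are analytic near $\m$ and that $\beta\in\mathcal B$. For all $r\in\mathbb N$ and
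$\theta>0$ there is $s_*$, and for all $s\ge s_*$ there are $C,\e_0>0$, such that if
$0<\e\le\e_0$ and
\begin{equation}\label{data}
\|u(0)\|_s\le\e,\qquad
|u_j(0)|\le\exp(-\e|j|^\theta)\quad\text{for }|j|\ge\e^{-1/\theta},
\end{equation}
then \eqref{EK} has a unique smooth solution on $[-\e^{-r},\e^{-r}]$, and
\[
\sup_{|t|\le\e^{-r}}\|u(t)\|_s\le C\e .
\]
For fixed $\m$ and fixed analytic $K,g$, the same holds on $\T^d_\nu$ for almost every $\nu$.
\end{theorem}

The exponent $\theta$ may be as small as one likes. Thus \eqref{data} is a pure
Sobolev condition up to an arbitrary power of $1/\e$. It holds for
small multiples of any Gevrey function. Some condition on the remaining
frequencies is necessary.

\begin{theorem}[\bf Sobolev instability]\label{thm2}
Consider \eqref{EK} on any $\T^d_\nu$, $d\ge2$, with $K,g$ smooth, $\beta>0$ arbitrary, and
\begin{equation}\label{gen}
K(\m)+\m K'(\m)\ne0 .
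\end{equation}
There is $s_1(d)$ such that for every $s\ge s_1$ there are $c,\e_0>0$ with the following
property. For $0<\e\le\e_0$ and $0<T\le c\,\e^{-1}\log\e^{-1}$ there is a smooth solution
on $[0,T]$ with
\[
\|u(0)\|_s\le\e,\qquad \sup_{0\le t\le T}\|u(t)\|_s\ge c\,\e\,e^{c\e T}.
\]
\end{theorem}

Under \eqref{gen}, therefore, a bound $\|u(t)\|_s\le C\e$ for the whole $\e$-ball of
$H^s$ holds on no time scale $T_\e$ with $\e T_\e\to\infty$. If $K$ is analytic and not of
the form $\kappa/\rho$, then \eqref{gen} excludes only a discrete set of densities.

\smallskip\noindent\textbf{Phase space and notation.}
Rescaling $\rho,\phi,t$, we assume $\m=K(\m)=1$, which does not change $\beta$.
We write \eqref{EK} as $\pa_tu=X(u)=(\pa_\phi H,-\pa_\rho H)$, where
\[
H=\int\tfrac12(1+\rho)|\nabla\phi|^2+\tfrac12K(1+\rho)|\nabla\rho|^2+G(1+\rho),
\qquad G'=g,\quad G(1)=g(1)=0 .
\]
The quadratic part $H_2$ has frequencies $\omega(j)=|j|\sqrt{|j|^2+\beta}$. We fix
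$s_0=d+6$. The projection on $|j|\in I$ is $\Pi_I$, and $\|\cdot\|$ is the norm, or the
operator norm, of $L^2$. We fix an even function $0\le\chi\le1$ of Gevrey class $2$, equal to $1$
on $[-\frac12,\frac12]$ and supported in $(-1,1)$.

\smallskip\noindent\textbf{Ideas of the proof.}
High frequencies follow the Hamiltonian
$\sqrt{(1+\rho)K(1+\rho)}\,|\xi|^2$, a time dependent perturbation of the flat
geodesic flow \emph{of the same order}. A normal form with remainder $\e^R|\xi|^2$ is
therefore useful only up to a power of $1/\e$.

In that range we construct an almost conserved operator, starting from a norm on
$\R^d$ which is constant along resonant directions. Its high powers show that
frequencies stay in thin shells, up to exponentially small errors. This propagates
\eqref{data} for a truncated system. The truncation error is then so small that it
survives a Gronwall estimate over the time $\e^{-r}$.

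Beyond that range, even a tiny resonance can trap a wave packet and carry it along. We
take a standing wave of size $\e$ and add much smaller waves, whose resonances open and
close at prescribed times. A packet is captured, carried and released over and over,
and each cycle multiplies its frequency by $1+c\e$.

\smallskip\noindent\textbf{Some comments.}
For $K=\kappa/\rho$, neither analyticity nor the second condition in \eqref{data} is
needed. This is due to Bambusi, Feola and Montalto \cite{BFM} for almost every flat metric.
Bambusi, Feola, Langella and Monzani \cite{BFLM} treat the equivalent Schr\"odinger
problem on every flat torus for almost every mass. What is new in Theorem \ref{thm1} is the
quasi-linear case. For quasi-linear equations, almost global results exist on the circle
\cite{BD} and on spheres \cite{De}. On tori of dimension $d\ge2$, the results we know
reach a fixed power of $\e$ \cite{IP,FGI,FMM}.

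Growth of Sobolev norms was obtained by other mechanisms in \cite{GS} for quantum
hydrodynamics, in \cite{CGIS} for quasi-linear Schr\"odinger equations near zero, and in
\cite{LMMT} for water waves. Theorem \ref{thm2} does not assert blow-up. We do not treat
general $K$ at the densities where \eqref{gen} fails.

Section \ref{sec:conf} adapts the theory of Nekhoroshev \cite{Ne}, whose quantum
versions \cite{BLM,BL} concern perturbations of lower order. Functions which are constant
along resonant directions are also used in \cite{DH}. Capture into resonance is
classical, see \cite[Ch.~6]{AKN}. Exponential acceleration in slowly driven classical
systems is studied in \cite{GT,PT}.

\section{Local theory}
By \cite[Theorem 1.1]{BMM}, data in $H^s$, $s\ge s_0$, with positive density have a unique
solution in $C([-T,T];H^s)$, where $T$ depends only on the $H^{s_0}$ norm and the minimum
of the density. The statement there is for the square torus. Passing to another lattice
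replaces $|\xi|^2$ by another positive quadratic form and does not affect the proof. So
smooth solutions persist as long as $\|u\|_{s_0}$ is small.

\begin{lemma}\label{lem:loc}
Let $k\ge s_0$ be an integer and let $\delta\le\delta_0(k)$. Let $u$ be a smooth solution and
$v$ a smooth function on $[0,T]$, with $\|u\|_{s_0},\|v\|_{s_0}\le\delta$. Put
$e=\pa_tv-X(v)$. Then
\begin{align}
\|u(t)\|_{2k+1}&\le Ce^{C\delta t}\|u(0)\|_{2k+1},\label{high}\\
\|(u-v)(t)\|_1&\le Ce^{C\delta t}\Big(\|(u-v)(0)\|_1+\int_0^t\|e\|_1\Big).\label{rel}
\end{align}
\end{lemma}
\begin{proof}
The function $w=\pa_t^ku$ solves $\pa_tw=dX(u)w+R$. Expressed through space derivatives,
$R$ is a sum of terms at least quadratic in $u$, with at most $2k+2$ derivatives in total
and at most $2k$ on each factor. The Gagliardo--Nirenberg inequalities give
$\|R\|_1\le C\delta\|u\|_{2k+1}$ and, by comparison with the linear system,
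$\|w\|_1\simeq\|u\|_{2k+1}$. Moreover $d^2H(u)[w,w]\simeq\|w\|_1^2$ and
\[
\tfrac d{dt}d^2H(u)[w,w]=d^3H(u)[\pa_tu,w,w]+2d^2H(u)[R,w]=O(\delta\|w\|_1^2).
\]
This gives \eqref{high}. For \eqref{rel} put $h=u-v$ and use the relative energy
(cf.\ \cite{GLT}) $H(u)-H(v)-dH(v)h\simeq\|h\|_1^2$. Its derivative is
\[
\big(dH(u)-dH(v)-d^2H(v)h\big)X(v)-d^2H(v)[e,h]
=O(\delta\|h\|_1^2+\|e\|_1\|h\|_1).\qedhere
\]
\end{proof}

\section{Small divisors}
We need one non-resonance statement for the low modes and one for the high modes.

\begin{definition}\label{def:nr}
The pair $(\Lambda,\beta)$ is non-resonant if there is an increasing sequence
$0<b_l\to\infty$, with $b_{l+1}\le4b_l$, such that the following holds. For every $p$ there
are $\gamma,\tau>0$ such that
\[
\Big|\sum_{i=1}^p\sigma_i\omega(j_i)\Big|\ge\gamma\,(1+\max_i|j_i|)^{-\tau}
\]
whenever $j_i\in\Lambda\setminus\{0\}$, $\sigma_i=\pm1$, and
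$\sum_{|j_i|<b_l}\sigma_i\ne0$ for some $l$.
\end{definition}

Conditions of this type appear in \cite{BFLM}. We include a proof of their genericity.

\begin{proposition}[\bf Measure estimate]\label{prop:meas}
For every $\Lambda$, the set $\mathcal B$ of $\beta$ such that $(\Lambda,\beta)$ is
non-resonant has full measure.
\end{proposition}
\begin{proof}
Choose $b_l\in(2^l,2^{l+1})$ at distance at least $c2^{-ld}$ from all the numbers $|j|$.
Let $\beta$ range in a compact interval. Call $\Omega(\beta)$ the sum to be estimated, and put
$M=1+\max|j_i|$ and $x_i=(|j_i|^2+\beta)^{-1}$. Then
\[
\Omega^{(n+1)}(\beta)=c_n\sum_i\sigma_i\sqrt{1-\beta x_i}\;x_i^n,\qquad c_n\neq0,\quad n\ge0 .
\]
We may assume $b_l\le4M$. There is a smooth step function $f$, with $C^p$ norm polynomial
in $M$, such that $f(x_i)=1$ if $|j_i|<b_l$ and $f(x_i)=0$ otherwise. Interpolate
$f(x)/\sqrt{1-\beta x}$ at the distinct $x_i$ by a polynomial of degree less than $p$. By
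Newton's formula its coefficients are $O(M^a)$, with $a=a(p,d)$. As
$|\sum\sigma_if(x_i)|\ge1$, we obtain $\max_{1\le n\le p}|\Omega^{(n)}|\ge cM^{-a}$.

All derivatives of $\Omega$ of positive order are $O(1)$. So the interval splits into
$O(M^a)$ pieces, on each of which one derivative stays above $cM^{-a}/2$ in modulus. The usual
sublevel estimate bounds the measure of $\{|\Omega|\le\eta\}$ by $CM^a(\eta M^a)^{1/p}$.
Take $\eta=\gamma M^{-\tau}$ with $\tau$ large, sum over the indices, and let $\gamma\to0$.
\end{proof}

Non-resonance is invariant under $(\Lambda,\beta)\mapsto(t\Lambda,t^2\beta)$. For fixed
$\beta$ it thus holds at almost every point of each ray in the space of $\nu$, and hence for
almost every $\nu$.

\begin{lemma}[\bf A norm adapted to resonances]\label{lem:norm}
Let $b=d(4d+5)$ and let $L$ be large. There is a norm $\mathcal N$ on $\R^d$, with
$|\xi|\le\mathcal N(\xi)\le(1+L^{-1})|\xi|$, with the following property. For
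$k\in\Lambda$, $|k|\le L^2$, one has $\mathcal N(\xi)=\mathcal N(\xi')$ whenever
$\xi-\xi'\in\R k$ and both points lie in the cone $\{|k\cdot\xi|\le L^{-b}|\xi|\}$.
\end{lemma}
\begin{proof}
Put $\delta_l=L^{-1-(d-l)(4d+5)}$ and
\[
\mathcal N(\xi)^2=\max_M\,(1+\delta_{\dim M})\dist(\xi,M)^2 .
\]
Here $M$ runs over the subspaces spanned by lattice vectors of length at most $L^2$,
including $\{0\}$. Let $|\xi|=1$ and $|k\cdot\xi|\le L^{-b}$. Let $M$ be a maximizer, of
dimension $l$, and let $P$ be the projection on $M^\perp$. Then $|\xi-P\xi|^2\le\delta_l$.

Suppose $k\notin M$. Nonzero exterior products of lattice vectors are bounded below, so
$|Pk|\ge cL^{-2d}$. Hence
\[
\dist(\xi,M)^2-\dist(\xi,M+\R k)^2=\frac{(k\cdot P\xi)^2}{|Pk|^2}
\le CL^{4d+4}\delta_l=\frac CL\delta_{l+1},
\]
which contradicts maximality. So $k\in M$, and $\mathcal N(\xi+tk)\ge\mathcal N(\xi)$ for all
$t$. Exchanging $\xi$ and $\xi'$ gives equality.
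\end{proof}

\section{Confinement of high frequencies}\label{sec:conf}
Let $L$ be a large integer, $B=L^{b+4}$ and $\lambda\ge B^6$. We identify a family of
$2\times2$ matrices $a_k(t,\xi)$, $k\in\Lambda$, with the operator
$e^{\ii j\cdot x}\mapsto\sum_ka_k(t,j+\frac k2)e^{\ii(j+k)\cdot x}$. It has \emph{width} $w$ if
$a_k=0$ for $|k|>w$. The product is
$(aa')_k(\xi)=\sum_{l+l'=k}a_l(\xi+\frac{l'}2)a'_{l'}(\xi-\frac l2)$. Hence the norm
\[
|a|_\rr=\sup_t\sum_{k,\alpha}\frac{\rr^{|\alpha|}}{\alpha!^2}\sup_\xi|\pa_\xi^\alpha a_k|
\]
is submultiplicative and dominates $\|a\|$. If $a,a'$ have width $w$ and one of them is
scalar, the mean value theorem gives
\begin{equation}\label{comm}
|[a,a']|_{(1-\sigma)\rr}\le Cw\,\sigma^{-2}\rr^{-1}|a|_\rr|a'|_\rr,\qquad0<\sigma<1 .
\end{equation}
We take $\rr=c\lambda L/B$, where $c$ may decrease a bounded number of times.

Fix an integer $p\ge2$. In this section $a=O(\mu)$ means that $a$ has width $CL$ and that
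$|\pa_t^la|_\rr\le C\mu$ for the finitely many $l$ needed; at the outset $l\le p^2+1$
suffices. We define two classes:
\begin{itemize}
\item $P\in\cP(\mu)$ if $P=O(\mu\lambda^2)$ and its matrix trace is $O(\mu\lambda)$;
\item $S\in\cS(\mu)$ if $S$ is the sum of a scalar $O(\mu\lambda)$ and a matrix $O(\mu)$.
\end{itemize}
By \eqref{comm}, a commutator with a scalar gains $B/\lambda$. Also
$\tr[S,P]=\sum_{i,i'}[S_{ii'},P_{i'i}]$. So for $S\in\cS(\mu)$,
\begin{equation}\label{ad}
\ad_S:\quad O(\mu')\to O(B\mu\mu'),\qquad\cP(\mu')\to\cP(B\mu\mu'),\qquad
\cS(\mu')\to\cS(B\mu\mu').
\end{equation}
Let $E=\operatorname{diag}(1,-1)$ and $\cD=\ii\pa_t+E\Delta$. For an interval
$I\subset[\lambda,2\lambda]$, let $I^*$ be its $\lambda L^{-1/2}$-neighbourhood.

\begin{proposition}[\bf Confinement]\label{prop:conf}
Let $n\ge B$ be an integer, $\lambda\ge Ln^6$ and $T\lambda^3\le B^{p-1}$. Let $P_1,P_2$ be
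defined on $[0,T]$, have width $\lambda n^{-5}$, and be supported in
$\lambda/6\le|\xi|\le6\lambda$. Assume
\[
P_1\in\cP(B^{-4}),\qquad (EP_1)^*=EP_1,\qquad|P_2|_\rr\le\lambda^2B^{-p}.
\]
If $L$ is large, the propagator $\cU=\cU(t,t')$ of $(\cD-P_1-P_2)U=0$ satisfies
\[
\|\cU\|\le2,\qquad\|\Pi_I\,\cU\,(1-\Pi_{I^*})\|\le e^{-\sqrt n}.
\]
\end{proposition}

Let $F_0(\xi)$ be the convolution of $\min(\max(\mathcal N/\lambda,\frac1{10}),10)$ with a
Gevrey-$2$ probability density supported in a ball of radius $\lambda L/B$. Then
$F_0=O(1)$. By Lemma \ref{lem:norm},
\begin{equation}\label{inv}
F_0(\xi+\tfrac k2)=F_0(\xi-\tfrac k2)\qquad\text{if }\ |k|\le L^2,\quad
|\xi|\ge\lambda/7,\quad|k\cdot\xi|\le\lambda L^{-b-1}.
\end{equation}

\begin{lemma}[\bf Almost conserved operators]\label{lem:dress}
There are $F,\tilde E$ with $F-F_0\in\cS(B^{-1}\lambda^{-1})$ and $\tilde E-E=O(B^{-1})$,
whose commutators with $\cD-P_1$ are $O(\lambda^2B^{-p})$.
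\end{lemma}
\begin{proof}
All the symbols we produce are supported within distance $CL$ of the support of $P_1$. On
each matrix entry, $[\cD,\cdot]$ acts as $\ii\pa_t-\Omega$. Here $\Omega=\pm2k\cdot\xi$ on the
diagonal and $\Omega=\pm(2|\xi|^2+|k|^2/2)$ off it.

Let $Q\in\cP(\mu)$ with $EQ$ self-adjoint. Let $Z$ be its diagonal part multiplied by
$\chi(L^{b+1}k\cdot\xi/\lambda)$. It commutes with $E$ and, by \eqref{inv}, with $F_0$. Set
\[
S=-\sum_{l=0}^{p-1}\Omega^{-l-1}(\ii\pa_t)^l(Q-Z),\qquad R=\Omega^{-p}(\ii\pa_t)^p(Q-Z).
\]
Then $[\cD,S]=Q-Z-R\in\cP(\mu)$, $ES$ is skew-adjoint, and $R=O(\mu\lambda^2B^{-p})$. Each
factor $\Omega^{-1}$ contributes $B/\lambda$ on the diagonal and $\lambda^{-2}$ off it. The
terms $l=0$ of the two diagonal entries differ by $(2k\cdot\xi)^{-1}\tr(Q-Z)=O(B\mu)$.
Therefore $S\in\cS(B^2\mu)$.

With a formal parameter $z$, we now look for $S=\sum_{l=1}^pz^lS_l$ such that
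\[
e^{-\ad_S}(\cD-zP_1)=\cD-\sum_{l=1}^pz^l(Z_l+R_l)\pmod{z^{p+1}}.
\]
At order $l$ this reads $[\cD,S_l]=Q_l-Z_l-R_l$. Here $Q_1=P_1$, and $Q_l$ is a real
combination of iterated commutators of the $S_{l'}$ with $P_1$ or with $[\cD,S_{l''}]$, where
$l',l''<l$. By induction and \eqref{ad}, $Q_l\in\cP(B^{-l-3})$ and $S_l\in\cS(B^{-l-1})$.

Let $F_l\in\cS(B^{-l}\lambda^{-1})$ be the coefficient of $z^l$ in $e^{\ad_S}F_0$, and let
$F=\sum_{l\le p}F_l$. As $F_0$ commutes with $\cD$ and the $Z_l$, the commutator
$[\cD-P_1,F]$ consists of $-[P_1,F_p]$ and of terms containing some $R_l$. All of these are
$O(\lambda^2B^{-p})$. Starting from $E$ instead of $F_0$ gives $\tilde E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:conf}]
If $(\cD-P_1)V=f$, the derivative of
$\operatorname{Re}\langle E\tilde EV,V\rangle=(1+O(B^{-1}))\|V\|^2$ is bounded by
\begin{equation}\label{en}
\|[\cD-P_1,\tilde E]\|\,\|V\|^2+C\|f\|\|V\| .
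\end{equation}
This gives $\|\cU\|\le2$.

Let $a$ have width $C\lambda n^{-5}$. For $l\le n$, the operator $\ad_F^la$ has width
$C'\lambda n^{-5}$. Use \eqref{comm} with $\sigma=1/n$ for the scalar part of $F$, and
recall that the rest of $F$ is $O(\lambda^{-1})$. This yields
$\|\ad_F^la\|\le(Cn^{-2})^l|a|_\rr$. From
$F^jaF^{-j}=\sum_l\binom jl(\ad_F^la)F^{-l}$, its analogue for $F^{-j}aF^j$, and
$\|F^{-1}\|\le20$, we get
\begin{equation}\label{conj}
\|F^jaF^{-j}\|\le2|a|_\rr,\qquad|j|\le n .
\end{equation}
The same holds with $F_0$ in place of $F$.

Apply \eqref{conj} to $a=[\cD-P_1,F]$ and $a=P_2$. If $(\cD-P_1-P_2)U=0$, then
$V=F^{\pm n}U$ satisfies $\|(\cD-P_1)V\|\le Cn\lambda^2B^{-p}\|V\|$. By \eqref{en},
$\|F^{\pm n}\cU F^{\mp n}\|\le2$.

Next, $F^nF_0^{-n}=\prod_{j=0}^{n-1}F_0^j(FF_0^{-1})F_0^{-j}$, and each factor is within $C/B$
of the identity. The operator $F_0^{-n}F^n$ factors in the same way. Hence
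\[
\|F_0^{\pm n}\cU F_0^{\mp n}\|\le2e^{Cn/B}.
\]
The values of $F_0$ on $\{|\xi|\in I\}$ differ from those on either side of $I^*$ by a factor
at least $1+cL^{-1/2}$. As $n\ge L^2$, the second estimate follows.
\end{proof}

\section{Energy estimates}
In this section we prove Theorem \ref{thm1}. By reversibility we only consider $t\ge0$. The
parameters are chosen in the following order.
\begin{itemize}
\item $\delta>0$ is small in terms of $r,\Lambda,\beta$. We put
$L=\lceil\e^{-\delta}\rceil$, $B=L^{b+4}$, $N_0=B^7$ and $N_1=N_0^2$.
\item $\theta$ is small in terms of $\delta,r,d$. This is allowed, since decreasing $\theta$
weakens \eqref{data}. We put $N=\e^{-(r+3)/\theta}$ and $f(\lambda)=\e\lambda^\theta/4$.
\item $p$ satisfies $N^4\le B^{p-1}$.
\item $s$ is so large that $\eta:=L^{-(s-s_0)/2}\le B^{-p}N^{-d-4}$ and $s>s_0+2p^2+4$.
\end{itemize}
Let $\chi_N$ be the multiplier $\chi(|j|/N)$ and let $X_N$ be the vector field of
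$H_2+(H-H_2)\circ\chi_N$. Until Subsection \ref{ss:main}, $u$ denotes the solution of the
finite dimensional system $\pa_tu=X_N(u)$ whose datum is the projection on $|j|\le N$ of
the one in \eqref{data}. Set
\[
|u|_f=\sum_j|j|^2e^{f(|j|)}|u_j| .
\]

\begin{proposition}[\bf Bootstrap]\label{prop:boot}
If $\|u\|_s+|u|_f\le\e^{3/4}$ on $[0,T]$, with $T\le\e^{-r}$, then $\|u\|_s+|u|_f\le C\e$ on
$[0,T]$.
\end{proposition}

The next two lemmata are proved under this hypothesis.

\subsection{Low and high modes}
\begin{lemma}\label{lem:low}
$\|\Pi_{\le N_0}u(t)\|_s\le C\e$.
\end{lemma}
\begin{proof}
Write $\Pi_{\le N_1}u$ in complex symplectic coordinates $z_j$ in which
$H_2=\sum\omega(j)|z_j|^2$. Let $\|z\|_*^2=\sum m_j^2|z_j|^2$, where
$m_j\simeq\min(|j|,N_0)^s$ is constant on each of the shells cut out by the $b_l$. Then $z$
solves the Hamilton equations of the restriction of $H$ to $|j|\le N_1$, up to an error of norm
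\[
\|\Pi_{\le N_1}(X_N(u)-X_N(\Pi_{\le N_1}u))\|_*\le CN_0^sN_1^{2-s}\le\e^{r+2}.
\]
We apply the finite dimensional Birkhoff normal form, as in \cite{BG}. We remove the
monomials of degree at most $2r+3$ that do not commute with $\|z\|_*^2$. By Definition
\ref{def:nr}, their divisors are at least $\gamma(1+N_1)^{-\tau}$. The weight
$\min(\langle j\rangle,N_0)^s\langle j\rangle^d$ defines an algebra, uniformly in $N_0$.
So each product, derivative or division costs a power of $N_1$ which is independent of $s$.

We obtain an exponent $a$, independent of $s$ and $\delta$, and a canonical map $\Phi$ on
$\|z\|_*\le cN_1^{-a}$ such that $\|d\Phi^{\pm1}\|\le2$, $\Phi(0)=0$ and
\[
H\circ\Phi=H_2+Z+R,\qquad\{Z,\|z\|_*^2\}=0,\qquad\|X_R(z)\|_*\le CN_1^a\|z\|_*^{2r+3}.
\]
Choose $\delta$ so that $N_1^{a+1}\le\e^{-1/8}$. Then
$\frac d{dt}\|\Phi^{-1}(z)\|_*\le C\e^{r+2}$, which proves the lemma.
\end{proof}

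\begin{lemma}\label{lem:hi}
Let $n\ge B$, $Ln^6\le\lambda\le N$ and $I\subset[\lambda,2\lambda]$. Put
\[
v=\Pi_{\le\lambda n^{-6}}u,\qquad Q=X_N(u)-X_N(v)-dX_N(v)(u-v).
\]
Then
\[
\|\Pi_Iu(t)\|\le2\|\Pi_{I^*}u(0)\|+2\int_0^t\|\Pi_{I^*}Q\|+N^3e^{-\sqrt n}.
\]
\end{lemma}
\begin{proof}
Use the variable $U=(\rho+\ii\phi,\rho-\ii\phi)/\sqrt2$. Then
$\ii\,dX_N(v)=-E\Delta+P'$, with $EP'$ self-adjoint. Apart from the factors $\chi_N$, the
operator $P'$ consists of a constant matrix coming from $\beta$ and of a second order
differential operator. The coefficients of the latter are analytic functions of $v$ and
its derivatives which vanish at $v=0$. Its trace has order one, as it comes only from the
transport terms.

The norm $\sum|j|^2e^{|j|n^6/\lambda}|v_j|$ is small. So the frequencies above
$\lambda n^{-5}$ of these coefficients, and those of $X_N(v)$, have total size at most $Ce^{-n}$.

Discard these frequencies from $P'$. Multiply the result on both sides by a Gevrey cutoff
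equal to $1$ for $\lambda/4\le|j|\le4\lambda$ and supported in $\lambda/5\le|j|\le5\lambda$.
Write the operator so obtained as $P=P_1+P_2$, where $P_1$ collects $|k|\le L$. The equation
gives $\|\pa_t^lu\|_{s-2l}\le C\e^{3/4}$, so $P_1\in\cP(B^{-4})$. Also
$|P_2|_\rr\le C\lambda^2\eta^2$. Thus Proposition \ref{prop:conf} applies.

With $\Pi=\Pi_{[\lambda/2,3\lambda]}$, we have
\[
(\cD-P)\Pi U=[\Pi,P]U+\ii\Pi Q+O_{L^2}(N^2e^{-n}).
\]
The frequencies of $[\Pi,P]U$ are within $\lambda n^{-5}$ of $\lambda/2$ or of $3\lambda$,
hence outside $I^*$. Duhamel's formula concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:boot}}
For $\lambda\ge N_0$ take $n=B$ and $I=[\lambda,2\lambda]$. Tame estimates give
$\|Q\|_{s-2}\le C\|u\|_s\|u-v\|_{s_0}\le\eta^2$. Multiply the estimate of Lemma \ref{lem:hi} by
$\lambda^s$ and sum the squares over dyadic $\lambda$. This gives
$\|\Pi_{\ge N_0}u\|_s\le C\e$. With Lemma \ref{lem:low}, we get $\|u\|_s\le C\e$.

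This also bounds the part $|j|\le\e^{-1/\theta}$ of $|u|_f$. For
$\e^{-1/\theta}\le\lambda\le N$, take $I=\{\lambda\}$ and
$n=\lfloor L^{1/(24\theta)}\rfloor$. As $\theta$ is small,
\[
n\ge B,\qquad Ln^6\le\lambda,\qquad\sqrt n\ge\e^{-r-3}\gg f(N),\qquad
f(\lambda n^{-6})\ge L^{-1/4}f(\lambda).
\]
Expand $Q$ in a power series. In each monomial, order the frequencies as
$|j_1|\ge|j_2|\ge\cdots$. Then $|j_2|>\lambda n^{-6}$. By concavity, their sum $j$ satisfies
$f(|j|)\le f(|j_1|)+\theta\sum_{i\ge2}f(|j_i|)$. Using $\theta\le1/4$ and then the
Cauchy--Schwarz inequality,
\[
\sum_je^{f(|j|)}|Q_j|\le Ce^{-f(\lambda n^{-6})/4}\sum_{|j|>L}|j|^2e^{f(|j|)/2}|u_j|
\le C\eta\,e^{-L^{-1/4}f(\lambda)/4}.
\]
On $I^*$ we have $f\ge(1-L^{-1/2})f(\lambda)$. Therefore
$e^{f(\lambda)}\|\Pi_{I^*}Q\|\le C\eta$. The two conditions in \eqref{data} give
\begin{equation}\label{data2}
e^{2f(|j|)}|u_j(0)|\le|j|^{-s/2}.
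\end{equation}
Lemma \ref{lem:hi} now yields $e^{f(\lambda)}|u_j(t)|\le C\e^{-r}\eta$ for $|j|=\lambda$.
These frequencies contribute at most $CN^{d+2}\e^{-r}\eta\le\e$ to $|u|_f$. \qed

\subsection{Proof of Theorem \ref{thm1}}\label{ss:main}
Call $v$ the solution of the truncated system, and $u$ that of \eqref{EK}. By
\eqref{data} and \eqref{data2}, the conclusion of Proposition \ref{prop:boot} holds at $t=0$.
By continuity it holds on $[0,\e^{-r}]$. Hence
\[
\|(u-v)(0)\|_1+\|X_N(v)-X(v)\|_1\le C\sup_{\lambda\ge N/2}\lambda e^{-f(\lambda)}
\le\exp(-\e^{-r-1}).
\]
Fix $k\ge s$. Both $\|u(0)\|_{2k+1}$ and $\|v(t)\|_{2k+1}$ are bounded by a power of $1/\e$.
As long as $\|u\|_{s_0}\le\delta_0(k)$ and $t\le\e^{-r}$, interpolation between \eqref{high} and
\eqref{rel} gives
\[
\|(u-v)(t)\|_s\le\exp(C\e^{-r}-c\,\e^{-r-1})\le\e .
\]
So $\|u(t)\|_s\le C\e$, and the solution extends up to the time $\e^{-r}$. \qed

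\section{An accelerating cycle}\label{sec:cycle}
We turn to Theorem \ref{thm2}; the parameters of the previous sections are no longer in
use. We take solutions depending on two variables only. After a dilation, the torus is
$(\R/2\pi\Z)\times(\R/2\pi\nu\Z)$, with coordinates $(x,y)$ and momenta $(\xi,\zeta)$. Put
\[
a(\rho)=\big((1+\rho)K(1+\rho)\big)^{-1/2},\qquad\omega=\sqrt{1+\beta}.
\]
Then $a(0)=1$, and \eqref{gen} says that $a'(0)\neq0$. We may assume $T=i_*\pi/(2\omega)$
with $i_*$ an even integer.

\subsection{The standing wave}
The linear system has the solution $u^{(1)}=(\cos\omega t,-\omega\sin\omega t)\cos x$. The
frequency of the mode $\cos2x$ exceeds $2\omega$. So there is a time periodic $u^{(2)}(t,x)$
such that $v=\e u^{(1)}+\e^2u^{(2)}$ solves \eqref{EK} up to $O(\e^3)$.

Let $u^0(t,x)$ be the exact solution with datum $v(0)$. Use Lemma \ref{lem:loc} with $k=s_0$ and
$\delta=C\e$. For $t\le T\le c\e^{-1}\log\e^{-1}$ it bounds $u^0-v$ by $\e^{7/4}$ in $H^1$ and
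by $\e^{3/4}$ in $H^{2s_0+1}$. Interpolation closes the bootstrap and gives
\[
\|u^0-\e u^{(1)}\|_{s_0+1}\le C\e^{5/4}\quad\text{on }[0,T].
\]

For fixed $t$, the Hamiltonian $\h_0=(\xi^2+\zeta^2)/a(\rho^0(t,x))$ is integrable. At energy
$1$ its invariant tori are $\xi=\sqrt{a(\rho^0)-\zeta^2}$. With $\langle\cdot\rangle$ the mean
in $x$, the actions and the rotation number are
\[
I_1=\langle\xi\rangle,\qquad I_2=\zeta,\qquad\alpha=\langle\zeta/\xi\rangle .
\]
Other energies are obtained by homogeneity. We write $I_2/I_1=\Theta(t,\alpha)$.

Fix a small constant $\gamma$. Put $\alpha_*=(\gamma/(|a'(0)|\e))^{1/2}$ and
$\cc=\gamma^2/8$, and let $r=\alpha/\alpha_*$ range in $[\frac12,2]$. In this section $o(1)$
denotes a function whose $C^1$ norm in $(t,r)$ is as small as we wish when $\gamma$, and then
$\e$, are small. Write $\xi^2=\langle\xi^2\rangle(1+W)$. The implicit function theorem gives
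$W=\pm\gamma(r^2\cos\omega t\cos x+o(1))$. Moreover
\[
\langle(1+W)^{-j/2}\rangle=1+\tfrac{j(j+2)}8\langle W^2\rangle+O(\gamma^3).
\]
It follows that
\begin{align}
\log\Theta&=\log\alpha-\cc\,(r^4\cos^2\omega t+o(1)),\label{Theta}\\
\log\big(\langle\xi^{-8}\rangle/\langle\xi^{-4}\rangle\big)
&=4\log\alpha+22\cc\,(r^4\cos^2\omega t+o(1)).\label{R}
\end{align}

\subsection{The itinerary}
We define a continuous curve $I(t)$ with $I_2(0)=1$. It alternates between two regimes.
\begin{itemize}
\item In the $i$-th \emph{free phase}, $0\le i\le i_*$, the action $I$ is constant, with
$I_2/I_1=\vartheta_i$.
\item In the $i$-th \emph{episode} $[t_i',t_i'']$, $1\le i\le i_*$, the rotation number equals
$\alpha_i$ and $I_1+\alpha_iI_2$ is constant.
\end{itemize}
Thus $\Theta(t'_i,\alpha_i)=\vartheta_{i-1}$ and $\Theta(t''_i,\alpha_i)=\vartheta_i$. We start from
the values
\[
(\vartheta_i,\alpha_i)=\alpha_*(1+\tfrac\cc5,\,1+\tfrac{2\cc}5)\ \ (i\text{ odd}),\qquad
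(\vartheta_i,\alpha_i)=\alpha_*(1,\,1+\tfrac{3\cc}5)\ \ (i\text{ even}).
\]
By \eqref{Theta} we can place the $i$-th episode in the $i$-th monotonicity interval of
$\cos^2\omega t$. During it, $\cos^2\omega t$ goes approximately from $\frac25$ to $\frac15$ if
$i$ is odd, and from $\frac25$ to $\frac35$ if $i$ is even. Two consecutive episodes multiply
$I_2$ by
\[
\frac{(\alpha_1+\vartheta_0^{-1})(\alpha_2+\vartheta_1^{-1})}
{(\alpha_1+\vartheta_1^{-1})(\alpha_2+\vartheta_0^{-1})}
=1+\frac{(\alpha_2-\alpha_1)(\vartheta_0^{-1}-\vartheta_1^{-1})}
{(\alpha_1+\vartheta_1^{-1})(\alpha_2+\vartheta_0^{-1})}\ge1+c\e .
\]
So for all $(\vartheta_i,\alpha_i)$ close enough to these values,
\begin{equation}\label{gain}
I_2(T)\ge\tfrac12e^{c\e T}.
\end{equation}

Let $Q$ be an integer, large in terms of $\e$. Put $q_i=(Q+2^i)/\nu$, and take
$\alpha_i=P_i/q_i$ with $P_i>Q+2^i$ prime. The prime number theorem allows this with the
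required accuracy. For $q\in\Z/\nu$ we then have $q\alpha_i\in\Z$ only if $q\in q_i\Z$. In
particular,
\begin{equation}\label{sidon}
q_j\alpha_i\in\Z\ \Rightarrow\ j=i,\qquad
(q_j\pm q_l)\alpha_i\in\Z\setminus\{0\}\ \Rightarrow\ j=l=i .
\end{equation}
Let $M$ be a large absolute constant, fixed in Lemma \ref{lem:bar}. The set $\cR$ of
\emph{resonances} consists of the $\alpha\in[\alpha_*/2,2\alpha_*]$ with $q\alpha\in\Z$ for some
$q\in\Z/\nu$, $0<q\le2M\max q_i$. It is finite. A \emph{crossing} is a pair $(t,\alpha)$ such
that $t$ is interior to a free phase and the rotation number $\alpha$ of $I(t)$ lies in $\cR$.

\subsection{Control waves}
Consider the complex solutions $v=(v_\rho,v_\phi)(t,x)e^{\ii qy}$ of $\pa_tv=dX(u^0)v$. For
$q\alpha\in\Z$ define on them the functional
\[
\cL_q(t,\alpha)v=\int_0^{2\pi}v_\rho\,w\,dx,\qquad
w=\frac{a'(\rho^0)}{\xi}\exp\Big(\ii q\int_0^x\frac\zeta\xi\Big).
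\]
Here $\xi,\zeta$ refer to the torus of energy $1$ and rotation number $\alpha$ at time $t$.
On this torus $\dot x=2\xi/a$ and $dy/dx=\zeta/\xi$. So $\cL_qv$ is, up to a nonzero factor,
the mean along a closed orbit of the variation of $\h_0$ caused by $v$.

\begin{proposition}\label{prop:ctrl}
The $\vartheta_i$ can be chosen, arbitrarily close to the values above, so that the following
holds for every $i$.
\begin{itemize}
\item[(a)] There are finitely many crossings, and $\pa_t\Theta\ne0$ at each of them. The
rotation number is not in $\cR$ at $t=0$ and $t=T$.
\item[(b)] For $q=q_i$ and for $q=2q_i$, the four functionals $\cL_q,\pa_t\cL_q$ at
$(t'_i,\alpha_i)$ and $(t''_i,\alpha_i)$ are linearly independent.
\item[(c)] Let $(t,\alpha)$ be a crossing with $q_i\alpha\in\Z$, or let $\alpha=\alpha_i$ and
$t'_i<t<t''_i$. Then $\cL_{q_i}(t,\alpha)$ is not in the span of
$\cL_{q_i}(t'_i,\alpha_i)$ and $\cL_{q_i}(t''_i,\alpha_i)$.
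\end{itemize}
\end{proposition}
\begin{proof}
By Sard's theorem, (a) holds on an open dense set. Note that $(t_i',t_i'')$ depends on
$(\vartheta_{i-1},\vartheta_i)$ through a local diffeomorphism.

\emph{Step 1: three facts.} The linearized flow preserves
$\sigma(v,v')=\int v_\rho\overline{v'_\phi}-v_\phi\overline{v'_\rho}$. Up to a constant,
$\cL_q(t,\alpha)=\sigma(\cdot,\Psi_{t,\alpha})$, where $\Psi_{t,\alpha}$ is the solution equal to
$(0,f)$ at time $t$, with $f=\bar we^{\ii qy}$. Its $l$-th derivative with respect to the label
$t$ is the solution equal to $(\pa_t-dX(u^0))^l(0,f)$ at time $t$. First, this gives
\begin{equation}\label{sign}
\sigma(\Psi,\Psi)=0,\qquad\sigma(\pa_t\Psi,\Psi)=-\int(1+\rho^0)|\nabla f|^2<0 .
\end{equation}

Second, as $q\to\infty$,
\[
(\pa_t-dX(u^0))^{2l}(0,f)=(-q^4)^l\big[(0,\xi^{-4l}f)+O(q^{-1})\big].
\]
Near the episodes $\xi$ is not constant in $x$, so these vectors are independent for
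$l=0,\dots,3$. Hence on no time interval near an episode does $\Psi_{t,\alpha_i}$ stay in a
three dimensional space.

Third, let $E_0(v)=d^2H(u^0)[v,\bar v]\simeq\|v\|_1^2$ and
$E_1(v)=E_0(dX(u^0)v)\simeq\|v\|_3^2$. As in Lemma \ref{lem:loc},
$|\frac d{dt}\log E_l|\le C\e$ along linearized solutions, with $C$ independent of $q$. Let
$R(t,\alpha)$ be the value of $\log(E_1/q^4E_0)$ at $(0,f)$. It follows that
\begin{equation}\label{prop}
\Psi_{t,\alpha}\in\mathbb C\,\Psi_{t',\alpha'}\quad\Longrightarrow\quad
|R(t,\alpha)-R(t',\alpha')|\le C\e|t-t'| .
\end{equation}
The expression of $R$ makes sense for all real $\alpha$. As $q\to\infty$, it converges in $C^1$ to
\[
\log\frac{\langle K(1+\rho^0)\,(1+\rho^0)^2a^3a'^2\xi^{-8}\rangle}
{\langle(1+\rho^0)\,a\,a'^2\xi^{-4}\rangle}.
\]
So $R$ is also given by the right hand side of \eqref{R}.

\emph{Step 2: proof of (b).} Fix $t'_i$. By \eqref{sign}, $\Psi$ and $\pa_t\Psi$ at $t'_i$ span a
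plane. Suppose that $\Psi$ and $\pa_t\Psi$ were dependent modulo this plane for all $t''_i$ in
an interval. On a subinterval, $\Psi$ would then stay in a three dimensional space, which is
excluded. So (b) holds on an open dense set.

\emph{Step 3: proof of (c).} Suppose that
$\Psi_{t,\alpha}=c'\Psi_{t_i',\alpha_i}+c''\Psi_{t_i'',\alpha_i}$. Where $c'c''\neq0$, the right
hand side is an immersion of $(t_i',t_i'',c',c'')$, by (b). The left hand side lies on finitely
many smooth curves. So the solutions form a set of Hausdorff dimension at most one, and its
projection on the $(t_i',t_i'')$-plane has measure zero.

It remains to exclude $\Psi_{t,\alpha}=c\,\Psi_{t_e,\alpha_i}$, with $t_e\in\{t_i',t_i''\}$. If $t$
is interior to the episode, this contradicts \eqref{prop} and \eqref{R}. If $t$ is a crossing in
a free phase of which $t_e$ is not an endpoint, then $t$ and $t_e$ vary independently. For fixed
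$t$ the possible $t_e$ are isolated, by \eqref{sign}. So this occurs on a null set.

Finally, let $t_e$ be an endpoint of the free phase containing $t$, and let $\vartheta$ be the
parameter of that phase. Along the phase,
$R=4\log\vartheta+26\cc(\cos^2\omega t+o(1))$. The phase lies within two consecutive
monotonicity intervals of $\cos^2\omega t$. By \eqref{prop}, $t$ must be close to the mirror
image of $t_e$ in the other interval. Then $dt/d\vartheta$ and $dt_e/d\vartheta$ have opposite
signs, by \eqref{Theta}. At an accumulation point of such $\vartheta$, we could differentiate the
relation and pair it with $\Psi_{t,\alpha}$. By \eqref{sign}, the two signs would be equal. So
these $\vartheta$ are isolated.
\end{proof}

\section{Capture into resonance}
From now on $\e$ and the itinerary are fixed. We let $A\to0$ and put $N=A^{-M}$. The symbols $O$
and $o$ refer to this limit.

Let $v_i,\tilde v_i$ be linearized solutions with $y$-frequencies $q_i,2q_i$. These
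\emph{controls} will range in bounded subsets of finite dimensional spaces. Solving
\eqref{EK} order by order gives a smooth function
\[
u^A=u^0+\sum_{1\le l\le2Ms}A^lu^l,\qquad\pa_tu^A-X(u^A)=O(N^{-2s}).
\]
Here $u^1=\sum\operatorname{Re}v_i$, $u^2(0)=\sum\operatorname{Re}\tilde v_i(0)$, and $u^l(0)=0$
for $l\ge3$. The $y$-frequencies of $u^l$ are at most $l\max q_i$.

In the linearization at $u^A$, put $z=v_\rho/\mathsf g+\ii\mathsf gv_\phi$, where
$\mathsf g^4=(1+\rho^A)/K(1+\rho^A)$. A direct computation gives
\begin{equation}\label{lin}
\ii\pa_tz=\mathcal Hz+W_2\bar z,\qquad
\mathcal H=-\dv\big(a(\rho^A)^{-1}\nabla\big)
-\ii\big(\nabla\phi^A\cdot\nabla+\tfrac12\Delta\phi^A\big)+W_1,
\end{equation}
with $W_1,W_2$ smooth and $W_1$ real. Let $\cU(t)$ be the unitary propagator of $\mathcal H$.
Let $e_Z$, $Z=(x,y,\xi,\zeta)$, be the periodized Gaussian coherent states with semiclassical
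parameter $1/N$.

\begin{proposition}[\bf Acceleration]\label{prop:acc}
For small $A$ there are controls, and a point $Z$ with $\frac12\le|(\xi,\zeta)|\le2$, such that
$\|\Pi_{\ge NI_2(T)/2}\,\cU(T)e_Z\|\ge\frac12$.
\end{proposition}

\subsection{Normal form}
Up to a function of $(t,x,y)$, the semiclassical Weyl symbol of $\mathcal H$ is $N^2\h$, with
\[
\h=(\xi^2+\zeta^2)/a(\rho^A)+N^{-1}\nabla\phi^A\cdot(\xi,\zeta).
\]
We simplify the Liouville operator $\pa_t+N\{\h,\cdot\}$ near the itinerary by time dependent
canonical maps. Each map adds to $\h$ the time derivative of its generator, multiplied by $A^M$.
First pass to the action-angle variables $(I,\psi)$ of $\h_0$. Note that $\psi_2-y$ does not
depend on $y$, so the coefficient of $A^l$ has $\psi_2$-frequencies at most $l\max q_i$.

We then treat the orders $A^l$, $l<2M$, one after the other. A Fourier coefficient
$c_k(t,I)$, $k\neq0$, has the divisor $(k_1+k_2\alpha)\pa_{I_1}\h_0$. If it vanishes at
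$\bar\alpha\in\cR$, we keep the term $\chi_{\bar\alpha}(\alpha)c_k(t,\pi I)$. Here
$\chi_{\bar\alpha}$ is a cutoff equal to $1$ near $\bar\alpha$, and $\pi I$ is the point of
$I+\R k$ with rotation number $\bar\alpha$. What is left is smoothly divisible by the divisor,
since $\pa_\alpha\Theta>0$, and is removed by a Lie transform. The result is
\begin{equation}\label{nf}
\h=\h_*(t,I)+\sum_{\bar\alpha\in\cR}\chi_{\bar\alpha}V_{\bar\alpha}+O(A^{2M}),\qquad
\h_*=\h_0+O(A^2).
\end{equation}
We take the cutoffs narrow, independently of $A$ and of the controls. The itinerary then meets
their supports only in the interior of disjoint time intervals, one around each crossing and one
around each episode. We call these intervals \emph{events}. In each event only one
$\bar\alpha$ is involved, and $\pa_t\Theta(t,\bar\alpha)\ne0$.

Fix an event. Let $k$ be a primitive resonant vector, and complete it to a lattice basis
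$(k,k')$. Put $I=pk+nk'$ and $\varphi=k\cdot\psi$. Then $n$ is conserved by the normal form, and
\[
V_{\bar\alpha}=V(t,n,\varphi)=AV_1+A^2V_2+O(A^3)
\]
is a trigonometric polynomial in $\varphi$ of bounded degree and zero mean. Both $V_1$ and $V_2$ are
proportional to $n^2$, and
\begin{equation}\label{V1}
V_1=c(t)\,n^2\sum_{i:\ q_i\bar\alpha\in\Z}\operatorname{Re}
\big(\cL_{q_i}(t,\bar\alpha)v_i\;e^{\ii q_i(\psi_2-\bar\alpha\psi_1)}\big),\qquad c(t)\ne0 .
\end{equation}
If $\bar\alpha=\alpha_i$, then by \eqref{sidon} $V_1$ contains only the harmonics
$e^{\pm\ii\varphi}$ and $V_2$ only $e^{\pm2\ii\varphi}$. Among the $\tilde v_j$, only $\tilde v_i$ enters
$V_2$, and it does so additively through $\cL_{2q_i}(t,\alpha_i)\tilde v_i$.

Near the resonance, $\h_*$ is strictly convex in $p$, with minimum at $p_0(t,n)$. We choose the
sign of $k$ so that $\pa_tp_0>0$. Put $\mathsf k=\h_*-\h_*|_{p=p_0}$. For fixed $(t,n)$, the
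\emph{island} is the set $\{\mathsf k+V\le\max V\}$ in the $(\varphi,p)$-cylinder. The
\emph{action} of a closed curve is $\frac1{2\pi}\oint p\,d\varphi$. The upper and lower boundaries
of the island have actions
\begin{equation}\label{ppm}
p_\pm(t,n)=p_0+\frac1{2\pi}\int_0^{2\pi}\mathcal G\big(t,n,\pm\sqrt{\max V-V}\big)d\varphi ,
\end{equation}
where $\mathcal G$ is the smooth inverse of $p-p_0\mapsto\operatorname{sign}(p-p_0)\sqrt{\mathsf k}$.

\subsection{Barriers}
Let $f_0=A^{-2}f((I-I(0))/A)$ be a probability density, written in the coordinates of
\eqref{nf}, with $f$ a fixed function supported in the unit disc. Define
\[
d\mu_t(Z)=\Big(\frac N{2\pi}\Big)^2\Big(\int|\langle\cU(t)e_{Z'},e_Z\rangle|^2f_0(Z')\,dZ'\Big)dZ .
\]
Coherent states resolve the identity. So $\mu_t$ has mass $1+o(1)$ and
\begin{equation}\label{dens}
d\mu_t\le C_0A^{-2}dZ,
\end{equation}
with $C_0$ independent of the controls.

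For $F$ supported in a fixed compact set, $\int F\,d\mu_t$ is the expectation of the anti-Wick
quantization of $F$. This differs from the Weyl quantization by $O(N^{-1}\|F\|_{C^m})$, with $m$
an absolute constant. The commutator of the latter with $\ii\mathcal H$ is the quantization of
$N\{\h,F\}$, up to an error of the same size \cite[Ch.~4--5]{Zw}. Hence
\begin{equation}\label{liou}
\Big|\Big[\int F\,d\mu_t\Big]_{t=t'}^{t=t''}\Big|\le
C\sup_t\big(N^{-1}\|F\|_{C^m}+\|\pa_tF+N\{\h,F\}\|_{C^m}\big).
\end{equation}
Both \eqref{dens} and \eqref{liou} persist under our canonical maps.

During an event, $n=n_*+O(A)$ on the part of phase space that matters. Masses are computed with a
weight $\chi((n-n_*)/CA)$, equal to $1$ there. A \emph{barrier} is a continuous family, indexed by
$(t,n)$, of closed level curves of the normal form in the $(\varphi,p)$-cylinder such that
\begin{itemize}
\item the gradient in $(\varphi,p)$ is at least $A^4$ on the curves;
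\item the action is a function $J(n)$ of $n$ alone, with bounded derivatives.
\end{itemize}
If $J\ge p_++cA$, or if $J\le p_--cA$, the curves of action $J$ around the cylinder form a
barrier, called \emph{upper} or \emph{lower}. Indeed $\mathsf k\ge c'A^2$ on them, by the
analogue of \eqref{ppm}.

\begin{lemma}\label{lem:bar}
If the integer $M$ is large enough, the mass between two barriers, or inside a contractible
barrier, is constant in time up to $o(1)$.
\end{lemma}
\begin{proof}
Let $\mathcal J(t,n,\varphi,p)$ be the action of the level curve through a point. Near a barrier,
the curves with $|\mathcal J-J|\le A^9$ are regular. Smooth the indicator function of the region
by a function of $(\mathcal J-J)/A^9$ and multiply it by the weight. Call the result $F$. By
\eqref{dens}, the smoothing changes the mass by $o(1)$.

The function $F$ commutes with the normal form $\h'$. The derivative $\pa_t\mathcal J$ has zero
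mean on each orbit of $\h'$; this is the classical identity behind adiabatic invariance. So
$\{\h',F_1\}=-\pa_tF$ has a solution $F_1$ with zero means, supported in the same layers.

Use $\h'$ as a coordinate in polynomially many charts. This bounds the derivatives of $F$ and
$F_1$ up to order $m+1$ by $O(A^{-C})$, where the exponent $C$ does not depend on $M$. Now
\eqref{liou}, applied to $F+F_1/N$, has right hand side $O(A^{M-C})$.
\end{proof}

We say that $\mu_t$ is \emph{$(C,\delta)$-concentrated} at $I_*$ if
$\mu_t\{|I-I_*|\le CA\}\ge1-\delta-o(1)$. Since $N^{-1/2}\ll A$, the measure $\mu_0$ is
$(2,0)$-concentrated at $I(0)$. Between events, concentration is preserved with $C$ replaced by
$2C$: apply \eqref{liou} to a function of $(I-I_*)/A$. We shall also use the following
consequence of \eqref{dens}. A set whose sections at fixed $n$ have area $\sigma A$ has mass
$O(\sigma)$, uniformly in the controls.

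\subsection{Crossings and episodes}
In the next two lemmata, points $I$ are written as $(p,n)$. The times $t_*,t'$ and the value $n_*$
may depend on $A$, and they converge to the values given by the itinerary.

\begin{lemma}[\bf Crossing]\label{lem:cross}
Consider the event of a crossing. Assume that $V_1$ vanishes for all $t$, or that it is not the
zero function at the crossing time. Suppose that $\mu_t$ is $(C,\delta)$-concentrated at
$(p_+(t_*,n_*),n_*)$ when the event begins. Then at its end $\mu_t$ is
$(C',\delta')$-concentrated at $(p_-(t_*,n_*),n_*)$, for every $\delta'>\delta$. The constant $C'$
does not depend on the controls.
\end{lemma}
\begin{proof}
Let $V_*=V(t_*,n_*,\cdot)$ and $\mathsf d=A+|t-t_*|$. We claim that
\begin{equation}\label{width}
(p_\pm-p_0)(t,n)=(p_\pm-p_0)(t_*,n_*)+o(\mathsf d).
\end{equation}
Use \eqref{ppm} and $|\sqrt x-\sqrt y|\le\min(\sqrt{|x-y|},|x-y|/\sqrt y)$. If $V_1\equiv0$, then
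$V-V_*=O(A^2\mathsf d)$ and the first bound suffices. Otherwise $V-V_*=O(A\mathsf d)$, and
$(\max V_*-V_*)/A$ has a positive limit for almost every $\varphi$. Dominated convergence then gives
\eqref{width}.

Put $t_\pm=t_*\pm C_1A$, with $C_1$ large in terms of $C$ and $\h_0$. By \eqref{width}, two upper
barriers hold the mass until the time $t_-$.

Next we show that on $[t_-,t_+]$ the island is filled, up to an area $o(A)$, by boundedly many
discs enclosed by barriers. If $V_*=o(A^2)$, the island itself has area $o(A)$. Otherwise
$A^{-l}V_*$ tends to a nonconstant trigonometric polynomial, for $l=1$ or $l=2$. View
$\mathsf k+V$ and $\pa_\varphi V$ as functions of $(\varphi,p-p_0)$ near the island. As $(t,n)$
varies, they change by at most $\eta=C_2A^{l+1}$.

The set $\{|V_*'|\le2\eta\}$ consists of boundedly many intervals of length $o(1)$. Its image
under $V_*$ therefore consists of boundedly many intervals of length $o(\eta)$. Choose a level
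$E<\max V_*$, with $\max V_*-E=O(\eta)$, at distance at least $5\eta$ from this image. For all
$(t,n)$, the gradient is then at least $\eta$ on $\{|\mathsf k+V-E|\le2\eta\}$. Hence each
component of $\{\mathsf k+V\le E\}$ at $(t_*,n_*)$ continues to a family of discs of constant
area, bounded by levels within $\eta$ of $E$. The proof of \eqref{width} shows that the rest of the
island has area $o(A)$.

By Lemma \ref{lem:bar}, the mass we follow does not enter these discs. On $[t_-,t_+]$ it also stays
between the upper barrier of action
\[
p_0(t_+,n)+(p_+-p_0)(t_*,n_*)+\sigma A
\]
and the lower barrier of action $p_-(t_*,n_*)-C_3A$. Here $\sigma>0$ is arbitrary, and $C_3$ depends
only on $C,C_1,\h_0$. So at time $t_+$, up to a mass $O(\sigma)$, it lies below the island, with
action between $p_-(t_*,n_*)-C_3A$ and $p_-(t_+,n)-\sigma A$. By \eqref{width}, two lower barriers
hold it from then on.
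\end{proof}

Consider now an episode $[t',t'']$. Assume that
\begin{equation}\label{zero}
V_1=V_2=0\ \text{ at }t',t'',\qquad\pa_tV_1\not\equiv0\ \text{ at }t',t'',\qquad
V_1\not\equiv0\ \text{ for }t'<t<t''.
\end{equation}
Near an endpoint $t_e$, put $\tau=\pa_tp_0(t_e,n_*)(t-t_e)/A$. By \eqref{ppm} and \eqref{V1},
\begin{equation}\label{sep}
p_\pm=p_0(t_e,n)+A\big(\tau\pm\sqrt{\ell|\tau|}+o(1)\big)
\end{equation}
locally uniformly in $\tau$. Here $\ell$, called $\ell'$ at $t'$ and $\ell''$ at $t''$, is a fixed
positive multiple of $|\pa_t\cL_{q_i}(t_e,\alpha_i)v_i|$. For large $|\tau|$ we have
$|p_\pm-p_0|=O(A\sqrt{|\tau|})$, which is dominated by the displacement of $p_0$.

\begin{lemma}[\bf Capture and release]\label{lem:epi}
Let $\delta'>\delta$. Let $\ell'$ be large and $\ell''$ small in terms of $C$ and $\delta'-\delta$.
Suppose that $\mu_t$ is $(C,\delta)$-concentrated at $(p_0(t',n_*)+A\ell'/2,\,n_*)$ when the event
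begins. Then at its end $\mu_t$ is $(C',\delta')$-concentrated at $(p_0(t'',n_*),n_*)$. The constant
$C'$ depends on the controls only through $\ell',\ell''$, and is locally bounded in them.
\end{lemma}
\begin{proof}
We measure actions in units of $A$. For curves around the cylinder we take $p_0(t_e,n)$ as origin.
Let $\sigma>0$ be small.

\emph{Capture.} The incoming actions lie in $[0.4\ell',0.6\ell']$. For $\tau\le0$ we have
$\tau+\sqrt{\ell'|\tau|}\le\ell'/4$. So two upper barriers hold the mass until $\tau=0$. For
$0\le\tau\le\ell'/4$, by \eqref{sep}, it stays between the upper barrier $\frac34\ell'+\sigma$ and
the lower barrier $-\frac14\ell'-\sigma$. At $\tau=\ell'/4$ the boundaries of the island have
actions $\frac34\ell'+o(1)$ and $-\frac14\ell'+o(1)$. So, up to $O(\sigma)$, the mass is then inside
the contractible level curve of action $\ell'-\sigma$.

\emph{Transport.} Define $\tau_*$ by $2\sqrt{\ell''\tau_*}=\ell'$. Consider the time from
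$\tau=\ell'/4$ near $t'$ to $\tau=-\tau_*$ near $t''$. Let $\mathsf d\ge cA$ be the distance from
$t$ to $\{t',t''\}$. By \eqref{zero}, $V=AV_1+O(A^2\mathsf d)$, and $V_1$ is a pure harmonic of
amplitude comparable to $\mathsf d$. So $V$ has a single nondegenerate well. The action
$p_+-p_-$ of the island is at least $\ell'-o(1)$ units: this follows from \eqref{sep} near the
endpoints, and from $p_+-p_-\ge c\sqrt{A\mathsf d}$ elsewhere. The level of our curve thus stays at
distance $cA^2$ from both $\min V$ and $\max V$. Hence the curve is a barrier.

\emph{Release.} For $-\tau_*\le\tau\le0$, the mass stays between the upper barrier $\ell''$ and the
lower barrier $-\tau_*-\ell'$. At $\tau=0$, the region between the curves of action $\pm\ell''$ has
mass $O(\ell'')$. The rest lies between the curves of action $-\tau_*-\ell'$ and $-\ell''$. These are
lower barriers for all $\tau\ge0$, because $\tau-\sqrt{\ell''\tau}\ge-\ell''/4$.
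\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:acc}]
Share a total loss of mass $\frac14$ among the events. Go through them in chronological order and
choose $\ell'_i,\ell''_i$ as Lemma \ref{lem:epi} requires. This is not circular, since the constant
$C$ before an event depends on the controls only through the earlier $\ell'_j,\ell''_j$.

By Proposition \ref{prop:ctrl}(b), there is $v_i$ such that $\cL_{q_i}(t,\alpha_i)v_i$ vanishes at
$t_i'$ and $t_i''$ with the prescribed slopes. By (b), (c) and compactness, $v_i$ belongs to a finite
dimensional space of solutions with these two zeros, on which none of the following functionals
vanishes identically:
\[
\frac{\cL_{q_i}(t,\alpha_i)}{(t-t_i')(t-t_i'')}\quad(t_i'\le t\le t_i''),\qquad
\cL_{q_i}(t,\alpha)\quad\text{(crossings with }q_i\alpha\in\Z).
\]
Their kernels have real codimension two, so their union has measure zero. We move $v_i$ slightly, so
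that it avoids all of them.

Each crossing shifts the action by $O(\sqrt A)$, which is more than the width of the capture window.
So the times have to be adjusted. Keep the $t_i''$ fixed. Regard the crossing times and the $t_i'$ as
an unknown vector $\mathbf t$, close to its value $\mathbf t_0$ on the itinerary. By (b), we can correct
$v_i$ and then choose $\tilde v_i$, smoothly in $\mathbf t$, so that \eqref{zero} holds.

Starting from $I(0)$, define a point after each event. A crossing at time $t_*$ sends $(p,n)$ to
$(p_-(t_*,n),n)$, and an episode sends it to $(p_0(t''_i,n),n)$. The two lemmata apply in succession
if the incoming points satisfy
\[
p=p_+(t_*,n)\ \text{ at each crossing},\qquad p=p_0(t_i',n)+A\ell_i'/2\ \text{ at each episode}.
\]
This system for $\mathbf t$ is continuous, and it converges uniformly as $A\to0$. The limit system is
smooth and is solved by $\mathbf t_0$. Its Jacobian is triangular, with diagonal entries
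$\pa_tp_0\ne0$. By Brouwer's theorem there is a solution $\mathbf t(A)\to\mathbf t_0$.

With these controls, $\mu_T$ has mass at least $\frac34-o(1)$ in a region where
$\zeta=I_2(T)+o(1)$. Since $\mu_T$ is an average over $Z$ in the support of $f_0$, the proposition
follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Let $f(t)=\cU(t)e_Z$. Energy estimates give $\|f(t)\|_{H^\sigma}=O(N^\sigma)$ for every real $\sigma$.
The function
\[
f-\tfrac12a(\rho^A)W_2(1-\Delta)^{-1}\bar f
\]
solves \eqref{lin} up to $O(N^{-1})$ in $L^2$. So the solution of \eqref{lin} with datum $e_Z$ is
$f+O(N^{-1})$ in $L^2$.

Return to the variables $(v_\rho,v_\phi)$, remove the means of the datum, which are $O(N^{-\infty})$,
and multiply by $\e N^{-s}$. Since $\mathsf g$ is close to $1$, we obtain a real solution $h$ of the
linearization at $u^A$ with
\[
\|h(0)\|_s\le C_s\e,\qquad\|h(t)\|_{s_0}=O(N^{s_0-s}),\qquad
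\|\Pi_{\ge NI_2(T)/2}h(T)\|\ge\tfrac13\e N^{-s}.
\]
Here $C_s$ is independent of $\e$ when $A$ is small. Let $s\ge s_1:=2s_0+1$. Then $u^A+h$ solves
\eqref{EK} up to an error $O(N^{2s_0-2s})=o(N^{-s})$ in $H^1$.

Let $u$ be the exact solution with the same datum, so that $\|u(0)\|_s\le C_s'\e$. Apply Lemma
\ref{lem:loc} with $k=s_0$. As long as $\|u\|_{s_0}\le\delta_0$, the difference $u-u^A-h$ is bounded in
$H^{2s_0+1}$ and is $o(N^{-s})$ in $H^1$. It is therefore $o(1)$ in $H^{s_0}$, and $u$ exists on $[0,T]$.
As $u^A$ is bounded in $C^\infty$, \eqref{gain} gives, for small $A$,
\[
\|u(T)\|_s\ge\big(NI_2(T)/2\big)^s\,\tfrac14\e N^{-s}\ge c\,\e\,e^{c\e T}.
\]
Replacing $\e$ by $\e/C_s'$ concludes the proof. \qed

\begin{thebibliography}{99}
\bibitem{AKN} V.~I. Arnold, V.~V. Kozlov, A.~I. Neishtadt, \emph{Mathematical aspects of classical and celestial mechanics}, 3rd ed., Springer, 2006.
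\bibitem{BFLM} D. Bambusi, R. Feola, B. Langella, F. Monzani, \emph{Almost global existence for some Hamiltonian PDEs on manifolds with globally integrable geodesic flow}, arXiv:2402.00521.
\bibitem{BFM} D. Bambusi, R. Feola, R. Montalto, \emph{Almost global existence for some Hamiltonian PDEs with small Cauchy data on general tori}, arXiv:2208.00413.
\bibitem{BG} D. Bambusi, B. Gr\'ebert, \emph{Birkhoff normal form for partial differential equations with tame modulus}, Duke Math. J. 135 (2006).
\bibitem{BL} D. Bambusi, B. Langella, \emph{Growth of Sobolev norms in quasi integrable quantum systems}, arXiv:2202.04505.
\bibitem{BLM} D. Bambusi, B. Langella, R. Montalto, \emph{Growth of Sobolev norms for unbounded perturbations of the Schr\"odinger equation on flat tori}, arXiv:2012.02654.
\bibitem{BD} M. Berti, J.-M. Delort, \emph{Almost global solutions of capillary-gravity water waves equations on the circle}, Springer, 2018.
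\bibitem{BMM} M. Berti, A. Maspero, F. Murgante, \emph{Local well posedness of the Euler--Korteweg equations on $\T^d$}, arXiv:2007.11275.
\bibitem{CGIS} Y. Cacchi\`o, F. Giuliani, F. Iandoli, R. Scandone, \emph{Long time strong Sobolev instability for quasilinear NLS}, arXiv:2609.37593.
\bibitem{De} J.-M. Delort, \emph{Quasi-linear perturbations of Hamiltonian Klein--Gordon equations on spheres}, Mem. Amer. Math. Soc. 234 (2015).
\bibitem{DH} W. De Roeck, F. Huveneers, \emph{Asymptotic localization of energy in nondisordered oscillator chains}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{FGI} R. Feola, B. Gr\'ebert, F. Iandoli, \emph{Long time solutions for quasi-linear Hamiltonian perturbations of Schr\"odinger and Klein--Gordon equations on tori}, arXiv:2009.07553.
\bibitem{FIM} R. Feola, F. Iandoli, F. Murgante, \emph{Long-time stability of the quantum hydrodynamic system on irrational tori}, arXiv:2105.07243.
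\bibitem{FMM} R. Feola, R. Montalto, F. Murgante, \emph{Quasi-resonant normal form and quadratic lifespan for 3D gravity-capillary water waves}, arXiv:2604.20968.
\bibitem{GT} V. Gelfreich, D. Turaev, \emph{Unbounded energy growth in Hamiltonian systems with a slowly varying parameter}, Comm. Math. Phys. 283 (2008).
\bibitem{GLT} J. Giesselmann, C. Lattanzio, A.~E. Tzavaras, \emph{Relative energy for the Korteweg theory and related Hamiltonian flows in gas dynamics}, Arch. Ration. Mech. Anal. 223 (2017).
\bibitem{GS} F. Giuliani, R. Scandone, \emph{Energy cascade and Sobolev norms inflation for the quantum Euler equations on tori}, arXiv:2410.21080.
\bibitem{IP} A.~D. Ionescu, F. Pusateri, \emph{Long-time existence for multi-dimensional periodic water waves}, Geom. Funct. Anal. 29 (2019).
\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante, S. Terracina, \emph{Transfer of energy for pure-gravity water waves with constant vorticity}, arXiv:2604.08343.
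\bibitem{Ne} N.~N. Nekhoroshev, \emph{An exponential estimate of the time of stability of nearly integrable Hamiltonian systems}, Russian Math. Surveys 32 (1977).
\bibitem{PT} T. Pereira, D. Turaev, \emph{Exponential energy growth in adiabatically changing Hamiltonian systems}, Phys. Rev. E 91 (2015), 010901.
\bibitem{Zw} M. Zworski, \emph{Semiclassical analysis}, Amer. Math. Soc., 2012.
\end{thebibliography}
\end{document}
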